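# A TORELLI THEOREM FOR DISCRETE INVARIANTS IN POSITIVE CHARACTERISTIC

Claude

*Autonomous unpublished manuscript*

**Abstract.** Modulo every large prime, a smooth projective family over a number field has a jump locus: the set of points where the $F$-zip on its de Rham cohomology is not the generic one. We prove that two families over the same base have the same jump loci at almost all primes if and only if their monodromy Lie algebras become isomorphic, as variations of Hodge structure, on a finite étale cover. If these Lie algebras are simple over $\mathbb Q$, infinitely many primes suffice. There is no hypothesis on the weight, on the Hodge numbers, or on the existence of ordinary fibres. For abelian schemes with full symplectic monodromy we obtain an isogeny criterion that uses only the non-ordinary locus in a single large characteristic.

## Introduction

Let $K\subset\mathbb C$ be a number field, let $S$ be a smooth quasi-projective scheme over $O_K[1/N]$ with geometrically connected fibres of positive dimension, and let $f\colon X\to S$ be smooth and projective. Over $\mathbb C$, the bundle $M=H^n_{\rm dR}(X/S)$ underlies a variation of Hodge structure. Modulo a large prime $\mathfrak p$ it is an $F$-zip in the sense of Moonen and Wedhorn [19], who showed that $F$-zips of a given type over an algebraically closed field form finitely many isomorphism classes. Their mod $p$ period map thus cuts the reduction of $S$ into finitely many locally closed loci, exactly one of which is dense. We call the complement $Z_{\mathfrak p}(M)\subset S(\overline{\mathbb F}_{\mathfrak p})$ of that locus the *jump locus*.

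In this paper we solve the Torelli problem for these loci: we determine exactly what they remember of the complex period map. Let $\mathfrak g(M)\subset{\rm End}(R^nf_*\mathbb Q)$ be the local system on $S(\mathbb C)$ formed by the Lie algebras of the algebraic monodromy groups. It is a variation of Hodge structure of weight $0$ with semisimple fibres. Let $M'=H^{n'}_{\rm dR}(X'/S)$ come from a second family over $S$. Our main result is as follows (cf. section (6.3)).

**Theorem 1.** *The following conditions are equivalent.*

1. *The variations of Hodge structure $\mathfrak g(M)$ and $\mathfrak g(M')$ become isomorphic on a finite étale cover of $S_{\mathbb C}$.*
2. *$Z_{\mathfrak p}(M)=Z_{\mathfrak p}(M')$ for all but finitely many primes $\mathfrak p$.*
3. *$Z_{\mathfrak p}(M)=Z_{\mathfrak p}(M')$ for a set of primes $\mathfrak p$ of density one.*

*If both monodromy Lie algebras are simple over $\mathbb Q$, these are also equivalent to:*

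4. *$Z_{\mathfrak p}(M)=Z_{\mathfrak p}(M')$ for infinitely many primes $\mathfrak p$.*

The jump loci enter only as sets, without multiplicities and without the isomorphism types of the $F$-zips. The theorem requires no information on ordinary reduction, which for general families is conjectural.

Over a curve we prove more. Call $M$ and $M'$ *independent* if the connected monodromy group of $M\oplus M'$ is the product of those of $M$ and $M'$. Write $p$ for the residue characteristic of $\mathfrak p$.

**Theorem 2.** *Let $S$ be a curve. If $M$ has infinite monodromy, there is a $c>0$ such that $\#Z_{\mathfrak p}(M)\ge cp$ for all large $p$. If moreover $M$ and $M'$ are independent, then*
$$\frac{\#\bigl(Z_{\mathfrak p}(M)\cap Z_{\mathfrak p}(M')\bigr)}{\#\bigl(Z_{\mathfrak p}(M)\cup Z_{\mathfrak p}(M')\bigr)}\longrightarrow 0\qquad(p\to\infty).$$

The arguments are uniform in algebraic families. For abelian varieties this gives a statement in a single characteristic (cf. section (6.4)). We say that a polarized abelian scheme in odd characteristic has *full monodromy* if its geometric $2$-adic monodromy is Zariski dense in the symplectic group.

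**Theorem 3.** *Let $T$ be a scheme of finite type over $\mathbb Z$, and let $S\to T$ be smooth and quasi-projective with geometrically connected fibres. Let $A$ and $A'$ be polarized abelian schemes of positive dimension over $S$. There is a bound $p_0$ with the following property. Let $t$ be a geometric point of $T$ of characteristic $p>p_0$ at which $A_t$ and $A'_t$ have full monodromy. If $A_t$ and $A'_t$ have the same non-ordinary locus in $S_t$, then they are isogenous over a finite étale cover of $S_t$.*

The bound $p_0$ must depend on the family; see (6.5). We give no explicit value for it. We also do not know whether condition (4) of Theorem 1 suffices without the simplicity hypothesis.

The usual isogeny criteria, such as that of Khare and Larsen [15], use the eigenvalues of Frobenius. Here each fibre contributes one bit of information. The closest work we know on families in large characteristic is that of Urbanik and Yang [23], who use the connection in characteristic $0$ to control positive-dimensional components of special loci. Theorem 2 concerns isolated points, whose number grows with $p$. In form, our theorems resemble Yamanoi's unicity theorem for entire curves in abelian varieties [25], which likewise rests on an estimate for intersections with subvarieties of codimension two.

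The proof runs as follows. The monodromy Lie algebra is a direct summand of the $F$-zip ${\rm End}(M)$. To it we apply a version of the refinement process of [19], (3.5), which goes back to Lusztig. This produces a parabolic subalgebra that is *horizontal* for the Gauss–Manin connection. The jump locus turns out to be the set where this subalgebra fails to be transversal to the Hodge parabolic. It is therefore the zero set of a matrix coefficient of a horizontal line in an irreducible representation of the monodromy group. For two independent families we then construct, in characteristic $0$, an auxiliary form of degree $\nu$ whose reduction vanishes to order about $\nu^2$ at every common zero.

Several ingredients are borrowed. Studying the Hasse invariant through its differential equation is an idea of Igusa [11], and the horizontality we need is due to Katz [12]. The auxiliary form is an instance of Stepanov's method, applied to solutions of differential equations as in Heath-Brown [10] and Ghosh–Ward [8]. Sections 1 and 2 give self-contained versions of known facts on the $\mu$-ordinary zip and its Hasse invariant; compare Moonen [18], Pink–Wedhorn–Ziegler [21], Wortmann [24], Koskivirta–Wedhorn [16] and Goldring–Koskivirta [9].

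The paper is organized as follows. Section 1 introduces transversal $F$-zips, and Section 2 translates this notion into the language of parabolic subgroups. In Section 3 we bring in the monodromy group. Sections 4 and 5 contain the main work: we describe the jump locus over a curve and bound the common zeros. Section 6 deduces the three theorems.

## 1 Transversal $F$-zips

**(1.1)** In this section and the next, $k$ is an algebraically closed field of characteristic $p$, with Frobenius $\sigma$. We use $F$-zips $(V,C^\bullet,D_\bullet,\varphi_\bullet)$ as defined in [19], (1.5), with $q=p$. Thus $\varphi_i$ is an isomorphism $({\rm gr}^i_C)^{(p)}\to{\rm gr}^D_i$. Tensor products and duals exist, so ${\rm End}(V)$ is again an $F$-zip.

**(1.2)** Let $V$ be a finite-dimensional $k$-vector space. Let $\mu$ be a cocharacter of ${\rm GL}(V)$ with weight spaces $V^i$, and let $\Phi$ be a $\sigma$-linear bijection of $V$. We write $V(\mu,\Phi)$ for the $F$-zip with
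$$C^i=V^{\ge i},\qquad D_i=\Phi(V^{\le i}),$$
and with $\varphi_i$ induced by $\Phi$. Its endomorphism $F$-zip is given in the same way by ${\rm Ad}\,\mu$ and ${\rm Ad}\,\Phi$.

For $a\in{\rm End}(V)$ let $l(a)$ be its component of weight $0$. Suppose that $a\in{\rm GL}(V)$ preserves all $V^{\ge i}$, that $b\in{\rm GL}(V)$ preserves all $V^{\le i}$, and that $l(a)=l(b)$. Then $a$ is an isomorphism
$$V(\mu,\Phi)\xrightarrow{\ \sim\ }V(\mu,a\Phi b^{-1}).\tag{1.2.1}$$

**(1.3) Definition:** Let $V$ be an $F$-zip over a field. For a subspace $U\subset V$, let ${\rm gr}^0U$ be the image of $U\cap C^0$ in ${\rm gr}^0_C$, and let $\Psi(U)$ be the inverse image in $D_0$ of $\varphi_0\bigl(({\rm gr}^0U)^{(p)}\bigr)$. Put
$$V_0=\Psi(V)=D_0,\qquad V_{n+1}=\Psi(V_n).$$
As $\Psi$ preserves inclusions, this sequence decreases. It is constant for $n\ge\dim V$, with value $V_\infty$. We call $V$ *transversal* if $C^0+V_\infty=V$.

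These constructions commute with field extensions and direct sums.

**(1.4) Lemma:** *For an $F$-zip $V$ over a scheme, the function*
$$s\longmapsto e_n(V_s)=\sum_{i=0}^n\dim V_s/\bigl(C^0+(V_s)_i\bigr)$$
*is upper semicontinuous.*

*Proof:* Let $\psi$ be the composition $D_0\to{\rm gr}_0^D\to({\rm gr}^0_C)^{(p)}\subset(V/C^1)^{(p)}$, where the second map is $\varphi_0^{-1}$. We also write $\psi$ for its Frobenius twists. Consider the map of vector bundles
$$\lambda_n\colon\bigoplus_{i=0}^nD_0^{(p^i)}\longrightarrow V/C^0\oplus\bigoplus_{i=1}^n(V/C^1)^{(p^i)},\qquad (d_i)\mapsto(d_0,\ d_1-\psi d_0,\ \dots,\ d_n-\psi d_{n-1}).$$
It suffices to show that over a field its cokernel has dimension $e_n(V)$.

For $U\subset D_0$, let $\lambda_n^U$ be the restriction of $\lambda_n$ to the tuples with $d_n\in U^{(p^n)}$. Its last component has a cokernel of dimension $\dim V/(C^0+U)$. For $n\ge1$, on the kernel of that component $d_{n-1}$ ranges exactly over $\Psi(U)^{(p^{n-1})}$, and the other components do not involve $d_n$. Hence
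$$\dim{\rm coker}\,\lambda_n^U=\dim V/(C^0+U)+\dim{\rm coker}\,\lambda_{n-1}^{\Psi(U)}.$$
The assertion follows by induction, starting from $U=D_0$. ∎

**(1.5) Corollary:** *Let $V=V'\oplus V''$ be a direct sum of $F$-zips over an irreducible $k$-variety. The set of points where $V'$ is transversal is open. If it is not empty, it contains the dense Ekedahl–Oort locus of $V$.*

*Proof:* Take $n={\rm rk}\,V$. The set in question is given by $e_n(V'_s)=0$. On the dense locus of $V$, the sum $e_n(V'_s)+e_n(V''_s)$ has its generic value. By (1.4), so does each term. ∎

## 2 Transversality and parabolic subgroups

**(2.1)** Let $(V,\mu,\Phi)$ be as in (1.2). Let $G\subset{\rm GL}(V)$ be a connected semisimple subgroup normalized by $\mu$ and by $\Phi$. Then $\mathfrak g={\rm Lie}\,G$ is a sub-$F$-zip of ${\rm End}(V)$. The map $\tau={\rm Ad}\,\Phi$ is the Frobenius of $G$ for the $\mathbb F_p$-structure $V^{\Phi=1}$ on $V$.

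The cocharacter $\mu$ acts on $G$ through the adjoint group. It therefore defines opposite parabolics $P=LU$ and $P^-=LU^-$, with
$$\mathfrak p={\rm Lie}\,P=C^0\mathfrak g,\qquad \mathfrak u={\rm Lie}\,U=C^1\mathfrak g.$$
The projections of $P$ and $P^-$ to $L$ are given by $l$.

If $Q$ is a parabolic of $G$, then $P\cap Q$ contains a maximal torus, and $l(P\cap Q)$ is a parabolic of $L$ with Lie algebra ${\rm gr}^0({\rm Lie}\,Q)$; see [2], 4.4. Hence
$$Q_0=\tau(P^-),\qquad Q_{n+1}=\tau\bigl(U^-\cdot l(P\cap Q_n)\bigr)$$
is a decreasing sequence of parabolics with ${\rm Lie}\,Q_n=\mathfrak g_n$. Let $Q_\infty$ be its limit. If $Q_0$ is opposite to $P$, then $Q_\infty=Q_0$.

**(2.2) Lemma:** *The $F$-zip $\mathfrak g$ is transversal if and only if $Q_\infty$ is contained in a parabolic opposite to $P$.*

*Proof:* If $Q_\infty$ lies in such a parabolic, it contains its unipotent radical. So $\mathfrak p+\mathfrak g_\infty=\mathfrak g$.

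Conversely, transversality gives $\dim(\mathfrak p\cap\mathfrak g_\infty)=\dim\mathfrak g_\infty-\dim U^-$. Since $\Psi(\mathfrak g_\infty)=\mathfrak g_\infty$, this is also the dimension of ${\rm gr}^0\mathfrak g_\infty$. Hence $\mathfrak u\cap\mathfrak g_\infty=0$. With respect to a maximal torus in $P\cap Q_\infty$, no root of $U$ is then a root of $Q_\infty$. So $Q_\infty$ lies in the parabolic opposite to $P$ with respect to this torus. ∎

**(2.3) Proposition:** *Let $\Phi'\in G(k)\Phi$. If $\mathfrak g$ is transversal for both $\Phi$ and $\Phi'$, then $V(\mu,\Phi)\cong V(\mu,\Phi')$.*

*Proof:* By (1.2.1) we may replace $\Phi$ by $a\Phi b^{-1}$ for $(a,b)\in P\times P^-$ with $l(a)=l(b)$. This preserves the coset $G(k)\Phi$ and conjugates every $Q_n$ by $a$.

The parabolics opposite to $P$ are conjugate under $U$. By (2.2), taking $a\in U$ and $b=1$, we can arrange that $Q_\infty\subset P^-$. Then $Q_\infty=U^-\cdot l(P\cap Q_\infty)$, so $\tau(Q_\infty)=Q_\infty$. By Lang's theorem, $Q_\infty$ contains a $\tau$-stable Borel subgroup. The Borel subgroups of $P^-$ are conjugate under $L$. Taking $a=b\in L$, we can therefore arrange that $\Phi$ normalizes a prescribed Borel subgroup $B\subset P^-$. After doing the same for $\Phi'$, we have $\Phi'\in B\Phi$.

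Let $B$ act on itself by $b\cdot x=l(b)\,x\,\tau(b)^{-1}$. By (1.2.1), the isomorphism class of $V(\mu,x\Phi)$ depends only on the orbit of $x$. The stabilizer of $x$ is given by $\tau(b)=x^{-1}l(b)x$. In a basis of $V^{\Phi=1}$, these equations express the $p$th power of each entry of $b$ as a linear form in the entries of $b$. They have finitely many solutions. So all orbits are open, and as $B$ is irreducible there is only one. ∎

## 3 The monodromy group modulo $p$

**(3.1)** Let $R\subset\mathbb C$ be a finitely generated ring. The letter $t$ denotes a homomorphism from $R$ to an algebraically closed field $k$ of some characteristic $p>0$. A statement holds for *almost all $t$* if there is a non-zero $r\in R$ such that it holds whenever $t(r)\ne0$. For $R=O_K[1/N]$ this excludes finitely many primes.

If $R\subset R'\subset\mathbb C$ is finitely generated, almost all $t$ extend to $R'$. We may therefore enlarge $R$ finitely often. In particular we may assume that $R$ is smooth over $\mathbb Z$, that $p$ exceeds a given bound, and that finitely many given objects over $\mathbb C$ are defined over $R$.

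**(3.2)** Let $S$ be smooth and quasi-projective over $R$, with geometrically connected fibres of positive dimension. By a *de Rham bundle* we mean a finite sum $M=\bigoplus H^{n_i}_{\rm dR}(X_i/S)$ with $X_i\to S$ smooth and projective.

After enlarging $R$, the $X_i$ satisfy condition (D) of [19], (6.2): the Hodge sheaves are locally free and the Hodge–de Rham spectral sequence degenerates. Then $M_t$ is an $F$-zip on $S_t$. We write $Z_t(M)\subset S_t(k)$ for the complement of its dense Ekedahl–Oort locus.

The identity component $G_{\mathbb Q}$ of the algebraic monodromy group of $M$ is semisimple ([4], 4.2.9). Jump loci are compatible with pullback along dominant maps. After passing to a finite étale cover, we assume from now on that the monodromy group is connected.

**(3.3)** Choose $s_0\in S(R)$ and put $V=M_{s_0}$. Let $V^\otimes=\bigoplus_{1\le j\le j_0}V^{\otimes j}$. For large $j_0$, the group $G_{\mathbb C}$ is the pointwise stabilizer of its invariants in $V^\otimes_{\mathbb C}$. This follows from [5], Prop. 3.1; duals are not needed because $G_{\mathbb C}\subset{\rm SL}(V_{\mathbb C})$.

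By the Künneth formula, $M^\otimes$ is a direct summand of $H^\bullet_{\rm dR}(Y/S)$, where $Y$ is a disjoint union of fibre products of the $X_i$. Let $\bar Y$ be a smooth projective compactification of $Y$, and let $I$ be the image of
$$H^\bullet_{\rm dR}(\bar Y/R)\longrightarrow H^0(S,M^\otimes).\tag{3.3.1}$$
By the global invariant cycle theorem ([4], 4.1.1), $I_{\mathbb C}$ is the space of all horizontal sections. After enlarging $R$, the following hold.

- The module $I$ is free, and $I\otimes\mathcal O_S$ is a subbundle of $M^\otimes$.
- The pointwise stabilizer $G\subset{\rm GL}(V)$ of $I$ is a split semisimple group scheme, and the trace form is perfect on ${\rm Lie}\,G$.
- The isomorphisms $V\otimes\mathcal O\to M$ that are the identity on $I$ form a $G$-torsor $\mathcal T$ over $S$. It carries a connection that induces the Gauss–Manin connection on $M$.

We write $\mathfrak g(M)$ also for the subbundle $\mathcal T\times^G{\rm Lie}\,G$ of ${\rm End}(M)$.

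**(3.4)** Let $\mu$ be the cocharacter acting on $V_{\mathbb C}^{i,j}$ by $z^i$. It preserves $I_{\mathbb C}$, so it normalizes $G_{\mathbb C}$. We may assume it is defined over $R$. Define $P$ and $P^-$ as in (2.1).

Transport the Hodge cocharacters along a path in $S(\mathbb C)$ back to its origin $s_0$. This gives a continuous family $\mu_x$ with $\mu_0=\mu$. The Hodge structure on $I_{\mathbb C}$ comes from $\bar Y$, so it is constant, and hence $\mu_x(z)\mu(z)^{-1}\in G(\mathbb C)$. We thus have a continuous family of cocharacters of the reductive group $G_{\mathbb C}\rtimes_\mu\mathbb G_m$. Such a family stays in one conjugacy class, so all $\mu_x$ are conjugate under $G(\mathbb C)$.

It follows that the elements of $\mathcal T$ that respect the Hodge filtrations form a $P$-torsor $\mathcal T_P$ over $S_{\mathbb C}$. After enlarging $R$, this holds over $S$.

**(3.5) Proposition:** *For almost all $t$ there is a $\sigma$-linear bijection $\Phi$ of $V_t$, normalizing $G_t$, with the following property. Over every $s\in S_t(k)$ there is a point of $\mathcal T_P$ that is an isomorphism of $F$-zips $V_t(\mu,g\Phi)\to M_s$, for some $g\in G(k)$.*

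*Proof:* We use the following theorem of Mazur and Fontaine–Messing ([17]; [1], 8.26; [7], II.2). Let $W=W(k)$. Let $\mathcal X/W$ be smooth and proper, of relative dimension less than $p-1$, with free Hodge cohomology. Then the crystalline Frobenius $\phi$ on $H^n_{\rm dR}(\mathcal X/W)$ is divisible by $p^i$ on $C^i$. Modulo $p$, the map $p^{-i}\phi$ sends $C^i$ into $D_i$ and induces the inverse Cartier isomorphism $\varphi_i$.

By smoothness we can lift $t$ to $R\to W$, lift $s$ to $S(W)$, and choose $\alpha\in\mathcal T_P(W)$ over this lift. Let $\phi_s$ be the crystalline Frobenius, transported to $V_W$ by $\alpha$, and put $\Phi_s=\phi_s\circ\mu(p)^{-1}$. By the theorem, $\Phi_s$ is a $\sigma$-linear bijection of $V_W$, and $\alpha$ reduces to an isomorphism $V_t(\mu,\Phi_s)\to M_s$.

The fibre of (3.3.1) at $s$ commutes with Frobenius. Hence $\phi_s$ preserves $I_W[1/p]$ and acts on it by a bijection that does not depend on $s$. So $\Phi_s$ preserves the direct summand $I_W$ of $V_W^\otimes$, and its restriction to $I_W$ does not depend on $s$. It follows that $\Phi_s$ normalizes $G_W$ and that $\Phi_s\Phi_{s_0}^{-1}\in G(W)$. We take for $\Phi$ the reduction of $\Phi_{s_0}$. ∎

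**(3.6)** Both $\mu$ and $g\Phi$ preserve ${\rm Lie}\,G$ and its orthogonal complement for the trace form. So the projector onto $\mathfrak g(M)_t$ is an endomorphism of $F$-zips at each closed point, and hence over the reduced scheme $S_t$. Thus
$${\rm End}(M_t)=\mathfrak g(M)_t\oplus\mathfrak g(M)_t^\perp\tag{3.6.1}$$
is a direct sum of $F$-zips.

Now let $M$ and $M'$ be two de Rham bundles; we allow $M'=0$. *From here on, $V$, $G$, $\mathcal T$ and $\Phi$ refer to $M\oplus M'$.* Over $\mathbb Q$ there is a decomposition into ideals
$$\mathfrak g(M\oplus M')=\mathfrak a\oplus\mathfrak c\oplus\mathfrak a',$$
where $\mathfrak a$ is the kernel of the action on $M'$ and $\mathfrak a'$ is the kernel of the action on $M$. The bundles $M$ and $M'$ are independent if and only if $\mathfrak c=0$.

We may assume that the corresponding decomposition of bundles is defined over $R$. Since $\mu$ and $g\Phi$ preserve the two summands of $V_t$, they normalize the three corresponding normal subgroups of $G_t$. So the three ideals are direct summands as $F$-zips, and restriction gives isomorphisms
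$$\mathfrak a\oplus\mathfrak c\xrightarrow{\ \sim\ }\mathfrak g(M),\qquad\mathfrak a'\oplus\mathfrak c\xrightarrow{\ \sim\ }\mathfrak g(M').\tag{3.6.2}$$
These are isomorphisms of variations of Hodge structure over $\mathbb C$, and of $F$-zips for almost all $t$.

By a *factor* we mean a sum $\mathfrak h$ of some of $\mathfrak a,\mathfrak c,\mathfrak a'$. We write $H\subset G$ for the corresponding connected normal subgroup, and we put
$$\Sigma_t(\mathfrak h)=\{s\in S_t(k)\mid\text{the $F$-zip $\mathfrak h_s$ is not transversal}\}.$$

## 4 Horizontal parabolics over a curve

**(4.1)** In this section and the next, $S$ is a curve over $R$, with smooth compactification $\bar S$. We assume that the $X_i$ have projective semistable models over $\bar S$. By [14] this can be achieved by a finite cover, which does not change $G$.

The local monodromy is then unipotent. Deligne's canonical extension [3] extends $\mathcal T$ to a $G$-torsor on $\bar S$ with a logarithmic connection whose residues are nilpotent. For a representation $E$ of $G$ we write $\mathcal E$ for the associated bundle on $\bar S$. The reduction $\mathcal T_P$ also extends, because $G/P$ is proper.

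By Steenbrink [22], the extension of $M\oplus M'$ is the logarithmic de Rham bundle, the logarithmic Hodge sheaves are locally free, and the spectral sequence degenerates. We may assume all this over $R$. By [19], (6.7), the extension is then an $F$-zip on $\bar S_t$. By density, each factor $\mathfrak h$ is a direct summand of its endomorphism $F$-zip on all of $\bar S_t$.

Fix a non-zero rational vector field $\partial$ on $\bar S$. We use the same letter for the covariant derivative along it.

**(4.2) Lemma:** *Let $E$ be a representation of $G$ such that $E_{\mathbb C}$ is irreducible, and let $e$ be a non-zero rational section of $\mathcal E^\vee_{\mathbb C}$. There is a constant $c$ such that, for almost all $t$ and every horizontal line subbundle $\mathcal L\subset\mathcal E_t$, the restriction $e|_{\mathcal L}$ is non-zero and has order at most $c$ at every point of $\bar S_t$.*

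*Proof:* Let $r$ be the rank of $E$. As the monodromy is dense in $G_{\mathbb C}$, the connection on $\mathcal E^\vee$ over $\mathbb C(S)$ is irreducible. So $e,\partial e,\dots,\partial^{r-1}e$ is a basis over $\mathbb C(S)$.

Choose an effective divisor $\Delta$ that bounds the poles of this basis, of the dual basis, and of $\partial$ as a logarithmic vector field. These bounds persist for almost all $t$. Put $\delta=\deg\Delta$.

Let $v$ generate $\mathcal L$ near a point of $\bar S_t$. Then $\partial v=hv$, where $h$ has a pole of order at most $\delta$, and
$$\langle\partial^je,v\rangle=(\partial-h)^j\langle e,v\rangle.\tag{4.2.1}$$
Suppose $\langle e,v\rangle$ has order at least $m$. Then (4.2.1) has order at least $m-j(\delta+1)$. Expanding $v$ in the dual basis, we find that $v$ has order at least $m-r(\delta+1)$. But $v$ generates a subbundle, so its order is $0$. Hence $m\le r(\delta+1)$. ∎

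**(4.3)** Fix a factor $\mathfrak h$. Put $\mathfrak p=C^0\mathfrak h$ and $\mathfrak u=C^1\mathfrak h$. For the trace form on $\mathfrak h$, the orthogonal complement of a parabolic subalgebra is its nilradical. In particular $\mathfrak u=\mathfrak p^\perp$.

For a type $J$ of parabolics in $H$, let ${\rm Par}_J$ be the corresponding flag variety, of dimension $m_J$. Let $E_J\subset\bigwedge^{m_J}{\rm Lie}\,H$ be the representation generated by the top exterior power of a nilradical of type $J$. This is a highest weight line, so $E_J$ is irreducible over $\mathbb C$. After enlarging $R$, the map $Q\mapsto{\rm Lie}\,Q$ embeds the disjoint union of the ${\rm Par}_J$ into the Grassmannian of ${\rm Lie}\,H$, and $Q\mapsto\det({\rm Lie}\,Q)^\perp$ embeds ${\rm Par}_J$ into the space of lines of $E_J$.

For the type opposite to that of $\mathfrak p$ we omit the index $J$. Put $\mathcal N=\det(\mathfrak h/\mathfrak p)$. The projection $\mathfrak h\to\mathfrak h/\mathfrak p$ induces a non-zero map
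$$e\colon\mathcal E\longrightarrow\mathcal N,$$
which is defined over $R$.

**(4.4) Proposition:** *For almost all $t$ there is a horizontal line subbundle $\mathcal L\subset\mathcal E_t$, given by a section of the flag bundle with fibre ${\rm Par}$, such that $u=e|_{\mathcal L}\colon\mathcal L\to\mathcal N_t$ is non-zero and its zero set in $S_t$ is $\Sigma_t(\mathfrak h)$.*

*Proof:* Form the sequence (1.3) for $\mathfrak h$ over the function field of $S_t$. Extend its terms to subbundles $\mathfrak q_0\supset\mathfrak q_1\supset\dots\supset\mathfrak q_\infty$ on $\bar S_t$. On a dense open set these have fibres $(\mathfrak h_s)_n$, which are parabolic by (2.1) and (3.5). So each $\mathfrak q_n$ comes from a section of a flag bundle.

The conjugate filtration is horizontal, and $\varphi_0$ is horizontal for the canonical connection on $({\rm gr}^0_C)^{(p)}$; see [12] or [19], (6.6). The Frobenius pullback of any subspace is horizontal for the canonical connection. Hence $\Psi(U)$ is horizontal for every $U$, and all $\mathfrak q_n$ are horizontal.

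We claim that $\mathfrak p+\mathfrak q_\infty=\mathfrak h$ generically. For each type $J$, exterior multiplication with $\det\mathfrak u$ is a non-zero map on $\mathcal E_{J,\mathbb C}$, because some nilradical of type $J$ meets $\mathfrak u$ trivially. Choose, independently of $t$, a non-zero coordinate $e_J$ of this map over $\mathbb C(S)$. Now let $J$ be the type of $\mathfrak q_\infty$, and apply (4.2) to $e_J$ and the horizontal line $\det\mathfrak q_\infty^\perp$. We get $\mathfrak u\cap\mathfrak q_\infty^\perp=0$ generically, which proves the claim.

By (2.2) at a general point, a parabolic of the type of $\mathfrak q_\infty$ is contained in a parabolic of the type opposite to $\mathfrak p$, necessarily unique. Let $\tilde{\mathfrak q}\supset\mathfrak q_\infty$ be the resulting subbundle and $\mathfrak n$ its nilradical. They are horizontal, since the projection between the two flag varieties is $G$-equivariant. Put $\mathcal L=\det\mathfrak n$. Then $u(s)\ne0$ if and only if $\mathfrak p_s\oplus\mathfrak n_s=\mathfrak h_s$. In particular $u\ne0$.

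Let $s\in S_t(k)$. We have $(\mathfrak q_0)_s=(\mathfrak h_s)_0$, and we claim:

$(*)$ If $(\mathfrak q_n)_s=(\mathfrak h_s)_n$ and $\mathfrak p_s+(\mathfrak q_n)_s=\mathfrak h_s$, then $(\mathfrak q_{n+1})_s=(\mathfrak h_s)_{n+1}$.

Indeed, near $s$ the pair $(\mathfrak p,\mathfrak q_n)$ lies in the unique open orbit of pairs of parabolics of these types. So $\mathfrak p\cap\mathfrak q_n$ and $\mathfrak u\cap\mathfrak q_n$ have constant fibre dimension near $s$, and the formation of $\Psi(\mathfrak q_n)$ commutes with specialization to $s$.

Suppose $\mathfrak h_s$ is transversal. Then $(*)$ gives $(\mathfrak q_\infty)_s=(\mathfrak h_s)_\infty$. By (2.2), $\tilde{\mathfrak q}_s$ is opposite to $\mathfrak p_s$, so $u(s)\ne0$.

Conversely, suppose $u(s)\ne0$. Since $\mathfrak n\subset\mathfrak q_\infty$, we have $\mathfrak p_s+(\mathfrak q_n)_s=\mathfrak h_s$ for all $n$. Again $(*)$ gives $(\mathfrak q_\infty)_s=(\mathfrak h_s)_\infty$, so $\mathfrak h_s$ is transversal. ∎

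**(4.5) Proposition:** *Let $\mathfrak h\ne0$. Put $a=-\deg\mathcal N$, and let $d_t=\deg\mathcal N-\deg\mathcal L$ be the degree of the divisor of $u$. Then $a>0$, and there is a constant $c>0$ such that for almost all $t$:*

1. *$\#\Sigma_t(\mathfrak h)\le d_t\le c\,(\#\Sigma_t(\mathfrak h)+1)$;*
2. *$d_t\ge p-a$;*
3. *$d_t=(p-1)a$, if $p$ splits completely in a fixed number field $K'$ over which $G_{\mathbb Q}$ is split.*

*Proof:* We have $a=\deg\mathfrak u$. For a polarized variation of Hodge structure on a curve with unipotent local monodromy, the canonical extension of each step of the Hodge filtration has degree $\ge0$, with equality only if that step is flat (Peters [20]).

Suppose $a=0$. Then $\mathfrak u$ is stable under monodromy. It is thus a nilpotent ideal of $\mathfrak h$, hence zero. So $\mathfrak h$ has type $(0,0)$, and the monodromy on $\mathfrak h$ preserves a definite form and a lattice. It is therefore finite. This is impossible, as it is dense in the adjoint group of $H$.

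Assertion (1) follows from (4.4) and from (4.2), applied after a rational trivialization of $\mathcal N$.

For (2), the residues on $\mathcal L$ are nilpotent, hence zero. So $\mathcal L$ has a connection without poles, and $p$ divides $\deg\mathcal L$. Thus $d_t\equiv-a\pmod p$. As $d_t\ge0$, we get (2) for $p>a$.

For (3) we first show that $\tau$ preserves the type of every parabolic. Keep the notation of the proof of (3.5). Let $V_{\text{ét}}$ be the $p$-adic étale cohomology of the geometric generic fibre over $s_0\in S(W)$, and let $I_{\text{ét}}\subset V_{\text{ét}}^\otimes$ be the image of the cohomology of $\bar Y$. By smooth proper base change over $R[1/p]$ and comparison with singular cohomology, the pointwise stabilizer $G_{\text{ét}}$ of $I_{\text{ét}}$ is isomorphic to $G_{\mathbb Q}\otimes\mathbb Q_p$. It is split, by our assumption on $p$.

The crystalline comparison theorem [6], [7] gives an isomorphism
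$$V_{\text{ét}}\otimes B_{\rm cris}\cong V_W\otimes B_{\rm cris},$$
compatible with Frobenius, pullbacks and cup products. It identifies $I_{\text{ét}}$ with $I$, and hence $G_{\text{ét}}$ with $G$, over the fraction field of $B_{\rm cris}$. Every type of parabolic has a representative in $G_{\text{ét}}$ over $\mathbb Q_p$, and this representative is fixed by Frobenius. So $\phi_{s_0}$ preserves types. So does $\mu(p)$, which acts through the adjoint group. Hence $\Phi_{s_0}$ and its reduction preserve types.

It follows that $\mathfrak q_0$ has the type opposite to $\mathfrak p$. Therefore $\tilde{\mathfrak q}=\mathfrak q_0$ and $\mathfrak n=D_{-1}\mathfrak h$. Using the isomorphisms $\varphi_i$ on $\bar S_t$, we find
$$\deg\mathcal L=\sum_{i<0}\deg{\rm gr}^D_i\mathfrak h=p\sum_{i<0}\deg{\rm gr}^i_C\mathfrak h=-pa.$$
This gives (3). ∎

## 5 Common zeros of two Hasse invariants

**(5.1) Proposition:** *Let $\mathfrak h$ and $\mathfrak h'$ be factors with $\mathfrak h\cap\mathfrak h'=0$, and let $\varepsilon>0$. Then for almost all $t$,*
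$$\#\bigl(\Sigma_t(\mathfrak h)\cap\Sigma_t(\mathfrak h')\bigr)\le\varepsilon\,\bigl(\#\Sigma_t(\mathfrak h)+\#\Sigma_t(\mathfrak h')\bigr).$$

The proof occupies the rest of this section. We may assume that both factors are non-zero. We use the notation of Section 4 for $\mathfrak h$, and add a prime for $\mathfrak h'$. Since $a,a'>0$, the flag varieties ${\rm Par}$ and ${\rm Par}'$ have dimensions $m,m'\ge1$.

**(5.2)** *The auxiliary form.* Let $B_\nu$ be the quotient of ${\rm Sym}^\nu E^\vee$ by the forms that vanish on ${\rm Par}$. Over $\mathbb C$, the ring $\bigoplus B_\nu$ is a domain. By the Borel–Weil theorem and Weyl's formula, each $B_\nu$ is an irreducible representation of $H$, and its dimension is a polynomial $b(\nu)$ of degree $m$. Define $B'_\nu$ and $b'(\nu)$ in the same way.

The group $H$ acts trivially on $B'_\nu$, and $H'$ acts trivially on $B_\nu$. So $B_\nu\otimes B'_\nu$ is an irreducible representation of $G_{\mathbb C}$. This is where the hypothesis $\mathfrak h\cap\mathfrak h'=0$ is used.

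We work over $F=\mathbb C(S)$. After trivializing $\mathcal N$ and $\mathcal N'$ we have $e\in\mathcal B_1$ and $e'\in\mathcal B'_1$. In $\mathcal A=\mathcal B_\nu\otimes_F\mathcal B'_\nu$ consider the subspace
$$\mathcal J=e\,\mathcal B_{\nu-1}\otimes\mathcal B'_\nu+\mathcal B_\nu\otimes e'\,\mathcal B'_{\nu-1}.$$
Its codimension is $\gamma=\bigl(b(\nu)-b(\nu-1)\bigr)\bigl(b'(\nu)-b'(\nu-1)\bigr)$. Hence $\dim\mathcal A/\gamma\sim\nu^2/(mm')$ as $\nu\to\infty$. Put
$$\kappa=\lfloor\nu^2/(2mm')\rfloor.$$
For large $\nu$ we have $\kappa\gamma<\dim\mathcal A$.

Let $\mathcal J_j$ be the set of $f\in\mathcal A$ such that $f,\partial f,\dots,\partial^{j-1}f$ all lie in $\mathcal J$. By the Leibniz rule, $\mathcal J_j$ is an $F$-subspace, and the map $\mathcal J_j\to\mathcal A/\mathcal J$ given by $f\mapsto\partial^jf$ is $F$-linear. Its kernel is $\mathcal J_{j+1}$. So $\mathcal J_\kappa$ has codimension at most $\kappa\gamma$, and there is an element
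$$0\ne f\in\mathcal A\quad\text{with}\quad\partial^jf\in\mathcal J\ \text{ for }0\le j<\kappa.\tag{5.2.1}$$

**(5.3)** *Reduction modulo $p$.* Fix $\nu$ and $f$. After enlarging $R$, there is an open subscheme $S^\circ\subset S$, with complement in $\bar S$ finite over $R$, on which:

- $\partial$ is regular and nowhere zero;
- the trivializations of $\mathcal N$ and $\mathcal N'$ are defined;
- for $j<\kappa$ we have $\partial^jf=e\,x_j+e'\,y_j$, with regular sections $x_j$ and $y_j$.

Below, $O_\nu(1)$ denotes a quantity bounded independently of $t$.

Let $v$ and $v'$ be local generators of $\mathcal L$ and $\mathcal L'$. They lie on the cones over the flag varieties, so elements of $\mathcal B_\nu\otimes\mathcal B'_\nu$ can be evaluated at $(v,v')$. This embeds $(\mathcal L\otimes\mathcal L')^{\otimes\nu}$ as a horizontal line subbundle of $(\mathcal B_\nu\otimes\mathcal B'_\nu)^\vee_t$.

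By (4.2), for almost all $t$ the restriction $\bar f$ of $f$ to this line is non-zero. Its poles are bounded by those of $f$. So its divisor of zeros has degree at most
$$-\nu(\deg\mathcal L+\deg\mathcal L')+O_\nu(1)=\nu(d_t+d'_t)+O_\nu(1).$$

Let $s\in S^\circ_t$ lie in both $\Sigma_t(\mathfrak h)$ and $\Sigma_t(\mathfrak h')$. By (4.4), both $e(v)$ and $e'(v')$ vanish at $s$. By (5.2.1), so does $(\partial^jf)(v,v')$ for $j<\kappa$. Now apply (4.2.1), in which $h$ is regular at $s$. By induction on $j$, the derivatives $\partial^j\bigl(f(v,v')\bigr)$ vanish at $s$ for $j<\kappa$. If $p>\kappa$, it follows that $\bar f$ vanishes at $s$ to order at least $\kappa$.

Counting zeros and using (4.5)(1), we obtain
$$\#\bigl(\Sigma_t(\mathfrak h)\cap\Sigma_t(\mathfrak h')\bigr)\le\frac{c\,\nu}{\kappa}\bigl(\#\Sigma_t(\mathfrak h)+\#\Sigma_t(\mathfrak h')\bigr)+O_\nu(1),$$
with $c$ independent of $\nu$. Choose $\nu$ such that $c\nu/\kappa<\varepsilon/2$. By (4.5)(1) and (2), $\#\Sigma_t(\mathfrak h)$ tends to infinity with $p$, so the last term is absorbed for large $p$. This proves (5.1). ∎

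## 6 Applications to families of varieties

The base $S$ is again of arbitrary positive dimension. By the Lefschetz theorem there is a smooth curve mapping to $S_{\mathbb C}$ whose fundamental group surjects onto that of $S_{\mathbb C}$. A finite cover of it satisfies the assumptions of (4.1). We call such a cover, spread out over $R$, a *test curve*. Restriction to a test curve preserves $G$ and the factors, and $\Sigma_t(\mathfrak h)$ is replaced by its inverse image.

**(6.1) Proposition:** *For almost all $t$,*
$$Z_t(M)=\Sigma_t(\mathfrak a)\cup\Sigma_t(\mathfrak c),\qquad Z_t(M')=\Sigma_t(\mathfrak a')\cup\Sigma_t(\mathfrak c).$$

*Proof:* By (3.6.2) and symmetry, it suffices to show that the dense Ekedahl–Oort locus of $M_t$ equals the set $\Omega$ of points where $\mathfrak g(M)$ is transversal.

By (4.4) on a test curve, $\Omega$ is not empty. By (1.5) and (3.6.1), it is open and contains the dense locus of ${\rm End}(M_t)$, hence that of $M_t$. By (3.5) and (2.3), applied to $M$ alone, the $F$-zips $M_s$ with $s\in\Omega$ are all isomorphic. This gives the other inclusion. ∎

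**(6.2) Theorem:** *Let $K'$ be as in (4.5).*

1. *If $\mathfrak a=0$, then $Z_t(M)\subset Z_t(M')$ for almost all $t$.*
2. *If $\mathfrak a\ne0$, then $Z_t(M)\not\subset Z_t(M')$ for almost all $t$ whose characteristic splits completely in $K'$.*
3. *If $\mathfrak a\ne0$ and $\mathfrak c=0$, then $Z_t(M)\ne Z_t(M')$ for almost all $t$.*

*Proof:* The first assertion follows from (6.1). For the others we may pass to a test curve. Put $\mathfrak h=\mathfrak a$ and $\mathfrak h'=\mathfrak a'\oplus\mathfrak c$, so that $Z_t(M')=\Sigma_t(\mathfrak h')$.

In case (2), by (4.5) there are constants $c_1,c_2>0$ such that, for almost all $t$ of split characteristic,
$$\#\Sigma_t(\mathfrak h)\ge c_1p,\qquad\#\Sigma_t(\mathfrak h)+\#\Sigma_t(\mathfrak h')\le c_2p.$$
By (5.1) with $\varepsilon<c_1/c_2$, the set $\Sigma_t(\mathfrak h)$ is not contained in $\Sigma_t(\mathfrak h')$.

In case (3), the set $Z_t(M)=\Sigma_t(\mathfrak h)$ is finite and non-empty. By (5.1) with $\varepsilon=1/4$, it differs from $\Sigma_t(\mathfrak h')$. ∎

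**(6.3)** *Proof of Theorems 1 and 2.* Condition (1) of Theorem 1 is equivalent to $\mathfrak a=\mathfrak a'=0$. One direction is (3.6.2). For the other, an isomorphism of local systems $\mathfrak g(M)\cong\mathfrak g(M')$ on a finite étale cover is $G$-equivariant. But $\mathfrak a$ acts faithfully on $\mathfrak g(M)$ and trivially on $\mathfrak g(M')$. So $\mathfrak a=0$, and likewise $\mathfrak a'=0$.

Hence (1) implies (2) by (6.2)(1). Clearly (2) implies (3) and (4).

By Chebotarev's theorem, the primes of $K$ whose residue characteristic splits completely in $K'$ have positive density. So (3) implies (1) by (6.2)(2).

If both Lie algebras are simple over $\mathbb Q$ and (1) fails, then $\mathfrak c=0$ and $\mathfrak a\ne0$. In that case (4) fails by (6.2)(3). This proves Theorem 1.

For Theorem 2, a finite cover of the curve changes all cardinalities by a factor between $1$ and its degree. So we may assume (4.1). The lower bound then follows from (6.1) and (4.5), and the limit from (6.1) and (5.1). ∎

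**(6.4)** *Proof of Theorem 3.* By noetherian induction it suffices to treat a non-empty open subset of an integral affine scheme $T={\rm Spec}\,R$. If $R$ has positive characteristic, we take $p_0$ larger than that characteristic. Otherwise we embed $R$ in $\mathbb C$ and prove the assertion for almost all $t$.

For almost all $t$, the geometric $2$-adic monodromy groups on $S_t$ are conjugate to those on $S_{\mathbb C}$ ([13], 8.18.2). So we may assume that $M=H^1_{\rm dR}(A/S)$ and $M'=H^1_{\rm dR}(A'/S)$ both have the full symplectic group as monodromy group.

For $M$, the parabolics $P$ and $Q_0$ of (2.1) are then the stabilizers of the Lagrangian subspaces $C^1$ and $D_0$. We have $\mathfrak p+{\rm Lie}\,Q_0=\mathfrak g$ if and only if $C^1\cap D_0=0$, that is, if and only if the fibre is ordinary. In that case $Q_\infty=Q_0$. So by (6.1), $Z_t(M)$ is the non-ordinary locus of $A_t$. The same holds for $M'$ and $A'_t$.

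If $\mathfrak c=0$, the two loci differ for almost all $t$ by (6.2)(3), and there is nothing to prove.

Otherwise $\mathfrak a=\mathfrak a'=0$. The two local systems then both give the standard representation of one symplectic Lie algebra. On a finite étale cover with connected monodromy group, their homomorphisms form a $\mathbb Q$-vector space of dimension one. By [4], 4.1.2, this is a Hodge structure of weight $0$, so it has type $(0,0)$. By [4], 4.4.3, a non-zero multiple of a generator comes from an isogeny over the cover. After enlarging $R$, the cover and the isogeny are defined over $R$, and they specialize to every $t$. ∎

**(6.5) Example:** No bound in Theorem 3 works for all families at once. Let $p\ge5$, and let $h(\lambda)$ be the polynomial whose roots are the supersingular parameters of the Legendre curve $E_\lambda$. Let $z$ be transcendental over $\mathbb F_p$. Over an algebraic closure of $\mathbb F_p(z)$, let $\Gamma$ be an irreducible component of the plane curve
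$$h(\lambda)=z\,h(\lambda').$$
Let $S$ be the normalization of $\Gamma$, with the points where $\lambda$ or $\lambda'$ lies in $\{0,1\}$ removed.

Both coordinates are non-constant on $S$, so $E_\lambda$ and $E_{\lambda'}$ have full monodromy. By construction they have the same supersingular fibres.

If they were isogenous over a cover of $S$, then $\Gamma$ would satisfy a modular equation and would be defined over $\overline{\mathbb F}_p$. The function $h(\lambda)/h(\lambda')$ on $\Gamma$ would then be defined over $\overline{\mathbb F}_p$ too. But it is the transcendental constant $z$. So the two families are not isogenous.
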